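# Ancestral reconstruction and optimal phylogeny with constant indel rates, up to the Kesten–Stigum bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** A random string is broadcast down a $d$-ary tree with substitutions, insertions and deletions. Whenever reconstruction is possible without indels, we show that it remains possible at a small constant indel rate, in polynomial time and at any depth. The accuracy is arbitrarily close to the Bayes accuracy of the indel-free model. In the same regime we reconstruct an unknown $n$-leaf phylogeny as soon as all sequences have length $C\log n$, which extends the solution of Steel's conjecture to constant indel rates. For balanced trees with equal insertion and deletion probabilities $p$ in this regime, the optimal root length is $\Theta(\log n+p\log^2 n)$.

## 1. Introduction

We use the model of Andoni, Daskalakis, Hassidim and Roch [1]. The root of a tree with $n$ leaves holds a uniform string $X\in\{\pm1\}^k$. On each edge, each site independently undergoes three independent mutations. It is flipped with probability $(1-\theta)/2$, it is deleted with probability $p_d$, and a new uniform site is inserted to its right with probability $p_i$. We observe the leaf strings.

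### Previous results

*Without indels.* Let $\mathrm{err}(d,\theta)$ be the limit, as the depth grows, of the Bayes error for one root bit on the $d$-ary tree. It is below $1/2$ exactly when $d\theta^2>1$, the Kesten–Stigum bound [2, 3]. In this regime $\Theta(\log n)$ sites are necessary and sufficient to recover an unknown binary tree. This was Steel's conjecture, proved by Mossel [4] for balanced trees and by Daskalakis, Mossel and Roch [5] in general; see also [6]. Beyond the bound, polynomially many sites are needed [4].

*Ancestral strings with indels.* The best result I know for deep trees is that of [1]. It recovers the root position by position, but requires
$$d\text{ large},\qquad d\theta^2\ge C\log d,\qquad p_i+p_d=O(k^{-2/3}/\log n),\qquad k\ge C\log^3n .$$
Constant rates have been handled on stars [7, 8] and on densely sampled trees of bounded height [9, 10].

*Phylogeny with indels.* Daskalakis and Roch [11] used polynomial sequence length. Andoni, Braverman and Hassidim [12] used polylogarithmic length at indel rate $O(1/\log^2 n)$. Ganesh and Zhang [13] allowed constant rates up to a Kesten–Stigum condition, with discretized edge lengths and sequence length $\log^\kappa n$ for a sufficiently large $\kappa$. Their method estimates sums over long blocks and does not recover ancestral strings.

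### New results

Say that $\hat X$ is *$(\eta,\delta)$-close* to $X$ if one can delete at most $\eta k$ symbols from each so that the remaining strings have equal length and differ in at most $\delta k$ places. Running times count arithmetic operations and are polynomial in the input size.

**Theorem 1.** Consider the known $d$-ary tree of depth $H$, with $d\ge2$ and $0<\theta<1$.

**(a)** Let $d\theta^2>1$ and $\eta>0$. There are $\varepsilon,c>0$ and a polynomial-time algorithm with the following property. For all $k$, all $H$ and all $p_i,p_d\le\varepsilon$, its output is $(\eta,\mathrm{err}(d,\theta)+\eta)$-close to $X$ with probability at least $1-3e^{-ck}$.

**(b)** Let $\delta<\mathrm{err}(d,\theta)$. There are $\eta,c>0$ such that, for all large $H$ and all indel rates, no estimator is $(\eta,\delta)$-close to $X$ with probability above $2e^{-ck}$.

Thus both the threshold and the accuracy in (a) are optimal.

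**Theorem 2.** Fix $0<\Delta\le g<\frac12\log2$. There are $\varepsilon,C_0>0$ and a polynomial-time algorithm with the following properties. Let $T$ be an unknown rooted binary tree with $n$ leaves, whose edge lengths $-\log\theta_e$ are multiples of $\Delta$ in $[\Delta,g]$. Let the indel probabilities be at most $\varepsilon$; they are unknown and may vary between edges.

**(a)** With probability at least $1-1/n$, either the algorithm outputs the unrooted tree $T$ or some vertex holds a string shorter than $C_0\log n$.

**(b)** The algorithm succeeds with probability at least $1-2/n$ in each of these cases:

- $T$ has depth $H$, every edge has $p_d\le\min(p_i,p)$, and $k\ge C(1+pH)\log n$;
- $T$ has any depth, every edge has $p_i\ge(1+b)p_d$ for a fixed $b>0$, and $k\ge C_b\log n$.

**(c)** On complete binary trees with equal edge lengths and $p_i=p_d=p\le1/2$, every algorithm needs $k=\Omega(\log n+p\log^2n)$ to succeed with probability $1/2$. This matches (b).

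The constant $\varepsilon$ is small and the degree of the polynomial is large. At the larger indel rates allowed in [13], their bound is not improved here.

### Outline

We align and combine strings recursively. Near the threshold, a combining rule must amplify a weak signal, so it also tends to amplify the bias caused by misalignment. Section 3 constructs a rule whose derivative in each input has conditional mean zero. To first order, any error in one input then becomes mean-zero noise, and the condition $d\theta^2>1$ makes that noise contract at the next step. Section 5 shows that the alignment is correct wherever faults are sparse at every scale. Section 6 joins these facts in one exponential-moment induction.

## 2. Setting

We work in a slightly more general model. Fix $d\ge2$, $m_0\ge1$ and $0<\theta_-\le\theta_+<1$ with $d\theta_-^2>1$. Every internal vertex has $d$ children, and leaves may lie at different depths. Every edge has a known correlation in $[\theta_-,\theta_+]$.

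On each edge, each site is *hit* with probability at most $\varepsilon$. A hit site is replaced by a random word of at most $m_0$ sites, made of new sites and possibly the site itself. These choices form the *history*. They are independent across sites and edges, and independent of the values. New sites have uniform values.

We let the value of a site evolve on the whole subtree below its birth, even where the site has been deleted. So each site $j$ carries an independent indel-free broadcast process $\sigma_x(j)$. The string $X_x$ lists the values of the sites present at $x$.

Below each leaf, attach a $d$-ary tree with correlation $1$ and no hits. The leaves and the added vertices are *terminal*. Write $T_x$ for the subtree at $x$, and $\Theta(x,y)$ for the product of the correlations along the path from $x$ to $y$.

We choose a large integer $\ell$, then a large integer $L$, and put $\varepsilon=e^{-L}$. Set
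$$D=d^\ell,\quad s=\theta_-^\ell,\quad \Lambda=Ds^2,\quad \gamma=\frac{d^3}{Ds},\quad \mu=\frac{1-\theta_+^2}{2},\quad \tau=\frac{\mu s}{6},$$
and $\beta=10^{-4}$, $t=2\cdot10^6$.

In Sections 2–6, constants $C$ depend only on $d$ and $\theta_\pm$. Constants $K$ may also depend on $\ell$ and $m_0$. Neither depends on $L$, the tree or the string lengths. Note that $\Lambda\to\infty$ as $\ell\to\infty$, and
$$D\gamma^2+\gamma/\tau\le C/\Lambda. \tag{1}$$

The *block* of a nonterminal vertex $u$ consists of the $\ell$ levels below it. Its bottom level is $V=V(u)$, with $|V|=D$.

## 3. The combining rule

**Lemma 3.** There is $M\ge1$, independent of $\ell$, such that for large $\ell$ every nonterminal $u$ has a multilinear map $G=G_u:[-M,M]^V\to[-M,M]$ with the following properties.

(i) There are fixed $c_{vv'}\in[0,C\gamma^2]$ such that, writing $y=z-z'$,
$$|G(z)-G(z')|\le C\gamma\sum_v|y_v|, \tag{2}$$
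$$|G(z)-G(z')|^2\le C\gamma^2\sum_vy_v^2+\sum_{v\ne v'}c_{vv'}y_vy_{v'}. \tag{3}$$

(ii) Let $\sigma$ be a broadcast process on $T_u$. Let each $z_v\in[-M,M]$ be a function of $\sigma|_{T_v}$ with $\mathbb E[z_v\mid\sigma_v]=\sigma_v$. Then
$$\mathbb E[G(z)\mid\sigma_u]=\sigma_u,\qquad \mathbb E\big[\partial_vG(z)\mid\sigma_u,\ \sigma|_{T_v}\big]=0\quad(v\in V). \tag{4}$$

*Proof.* Choose a child $u'$ of $u$ and a child $u''$ of $u'$. Take four disjoint branches: two below $u''$, one below $u'$ that avoids $u''$, and one below $u$ that avoids $u'$. They hang from $o_1=o_2=u''$, $o_3=u'$ and $o_4=u$. Let $V_i$ be the part of $V$ in branch $i$, so $|V_i|\ge D/d^3$.

*Step 1: bounded unbiased estimators.* Put
$$Q=\sum_{m\ge0}d^{-m}\theta_-^{-2(m+1)},\qquad \gamma_v=\frac1{Q|V_i|\Theta(o_i,v)}\le\gamma\quad(v\in V_i).$$
Given $\sigma_{o_i}=1$, the sum $W_i=\sum_{v\in V_i}\gamma_v\sigma_v$ has mean $1/Q$. Its second moment is $Q^{-2}$ times the average of $\Theta(o_i,v\wedge v')^{-2}$ over $v,v'\in V_i$, where $v\wedge v'$ is the last common ancestor. This is at most $1/Q$. Since $|\sin x-x|\le x^2/2$, we get $\mathbb E\sin W_i\ge1/(2Q)$.

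Let $\Pi_i(z)=\prod_{v\in V_i}(1+\mathrm i\gamma_vz_v)$. By (1), $\Pi_i(\sigma)=e^{\mathrm iW_i}+O(1/\Lambda)$. Since $\operatorname{Im}\Pi_i$ is odd,
$$\mathbb E[\operatorname{Im}\Pi_i(\sigma)\mid\sigma_{o_i}]=\lambda_i\sigma_{o_i},\qquad\text{with }\lambda_i\ge1/(4Q)\text{ for large }\ell.$$
Set $U_i=\operatorname{Im}\Pi_i/\lambda_i$. By multilinearity, $\mathbb E[U_i(z)\mid\sigma_{o_i}]=\sigma_{o_i}$.

For any fixed $M$ and large $\ell$, we have $|\Pi_i|\le\exp(M^2D\gamma^2/2)\le2$ on $[-M,M]^V$. Hence $|U_i|\le8Q$.

*Step 2: the majority polynomial.* Let $\theta_1=\Theta(u,u')$ and $\theta_2=\Theta(u',u'')$. An odd function of two signs is linear, and solving for the coefficients gives $\mathbb E[\sigma_{u'}\mid\sigma_u,\sigma_{u''}]=a\sigma_u+b\sigma_{u''}$ with
$$a=\frac{\theta_1(1-\theta_2^2)}{1-\theta_1^2\theta_2^2}\in[0,1],\qquad b=\frac{\theta_2(1-\theta_1^2)}{1-\theta_1^2\theta_2^2}\ge\theta_-(1-\theta_+^2).$$
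Define
$$\zeta=\frac{U_3-aU_4}{b},\qquad G=\frac{U_1+U_2+\zeta-U_1U_2\zeta}{2\theta_1\theta_2}.$$
The bounds $|U_i|\le8Q$ give a bound on $|G|$ that depends only on $d,\theta_\pm$. Take this bound as $M$, and then take $\ell$ large.

Condition on $\sigma_u,\sigma_{u''}$ and branches 3 and 4. Then $U_1,U_2$ are independent with mean $\sigma_{u''}$. So $G$ has conditional mean $\sigma_{u''}/(\theta_1\theta_2)$, which gives the first identity in (4). Also $1-U_1U_2$ has conditional mean zero, which gives the second identity for $v\in V_3\cup V_4$.

Now condition on $\sigma_u,\sigma_{u''}$ and branch 1. Then $U_2,\zeta$ are independent with mean $\sigma_{u''}$, so $1-U_2\zeta$ has mean zero. This handles $V_1$, and $V_2$ is symmetric. The map $G$ does not depend on the remaining coordinates.

Finally, $\partial_vU_i=\gamma_v\operatorname{Re}\Pi_i/\lambda_i+O(\gamma^2)$ for $v\in V_i$. Integrating along a segment gives
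$$|G(z)-G(z')|\le C\sum_{i=1}^4\Big|\sum_{v\in V_i}\gamma_vy_v\Big|+C\gamma^2\sum_v|y_v|.$$
This implies (2). Squaring and using $D\gamma^2\le1$ gives (3). ∎

The *ideal estimate* of site $j$ is $Z_u^*(j)=\sigma_u(j)$ for terminal $u$, and $Z^*_u(j)=G_u\big((Z_v^*(j))_{v\in V}\big)$ otherwise. It depends only on the process of site $j$, lies in $[-M,M]$, and has conditional mean $\sigma_u(j)$.

## 4. The algorithm and its invariant

Index every string of length $m$ by $\mathbb Z$. Positions $1,\dots,m$ are *real* and the others are *virtual*. Position $i\le0$ has label $(\text{left},i)$, and position $m+i$ with $i\ge1$ has label $(\text{right},i)$. A *window* is a set of $L$ consecutive positions.

The algorithm computes strings $Z_u$ with entries in $[-M,M]$. For terminal $u$, put $Z_u=X_u$. Otherwise proceed as follows.

1. **Matches.** For distinct $v,v'\in V$, two real windows of $Z_v$ and $Z_{v'}$ *match* if their inner product is at least $(1-\mu)\Theta(v,v')L$. If either window contains a virtual position, they match exactly when they have the same labels in the same places.

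2. **Links.** A path in $\mathbb Z^2$ may take *skips* $(1,0)$ and $(0,1)$. It may also take a *match step* $(L,L)$ from $(x,y)$ if the windows starting at $x$ and $y$ match. Positions $x$ of $Z_v$ and $y$ of $Z_{v'}$ are *linked* if there is an infinite path from $(x,y)$ on which every initial segment satisfies
$$\#\text{skips}\le\tfrac L{10}\,\#\text{match steps}.$$

3. **Columns.** A *column* consists of one real position in each of at least $0.9D$ of the strings, pairwise linked. Choose a sequence of columns whose positions increase strictly in every string, with the largest possible total number of entries.

4. **Output.** Apply $G_u$ to each column, using $0$ for missing entries. The result is $Z_u$.

This takes polynomial time. For step 2, let a skip cost $1$ and a match step earn $L/10$, and compute the least initial credit needed at $(x,y)$ by dynamic programming. Once $x>|Z_v|$ or $y>|Z_{v'}|$, this credit is $|(x-|Z_v|)-(y-|Z_{v'}|)|$. Step 3 is a dynamic program in the constant dimension $D$. Finally, $|Z_u|\le\sum_v|Z_v|/(0.9D)$ and no leaf has more than $D/2$ copies in $V$. So $|Z_u|$ never exceeds the total length of the leaf strings below $u$.

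For the analysis we construct a *frame* at each $u$. This is a set $\Gamma_u\subseteq\mathbb Z$ of sites of $X_u$ with a strictly increasing map $\pi_u$ from $\Gamma_u$ to the positions of $Z_u$. The map sends real sites to real positions, preserves virtual labels, and satisfies
$$\pi_u(j')-\pi_u(j)-1\le2(j'-j-1)\qquad(j<j'\text{ in }\Gamma_u). \tag{5}$$
At terminal vertices the frame is the identity on $\mathbb Z$. Define
$$\Phi_u(j)=\begin{cases}1&j\notin\Gamma_u,\\ 0&j\in\Gamma_u\text{ virtual},\\ \min\{1,\ \tau^{-2}(Z_u(\pi_u(j))-Z_u^*(j))^2\}&j\in\Gamma_u\text{ real}.\end{cases}$$
Let $\xi_u(j)=Z_u(\pi_u(j))-Z_u^*(j)$ if $j$ is real and $\Phi_u(j)<1$, and let $\xi_u(j)=0$ otherwise. Thus $\xi_u^2\le\tau^2\Phi_u$.

A subset of $\mathbb Z$ is *separated* if its points are at least $L$ apart. A *weight* is a function $w:\mathbb Z\to[0,\infty)$ with finite separated support.

**Proposition 4.** Let $X_u$ have any fixed length and independent entries with means in $[-\theta_+,\theta_+]$. Then every weight $w$ satisfies
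$$\log\mathbb E\,e^{t\langle w,\Phi_u\rangle}\le\frac1L\sum_j(e^{w_j}-1). \tag{6}$$

At terminal vertices $\Phi_u=0$, so (6) holds for every law of $X_u$. In Sections 5 and 6 we fix a nonterminal $u$ and a law of $X_u$ as in the proposition. We assume that frames satisfying (6) have been constructed at all strict descendants of $u$.

## 5. Analysis of the alignment

Let $I$ be the set of sites of $X_u$ that are hit somewhere in the block. Each real site belongs to $I$ independently, with probability at most $2D\varepsilon$. A site is *calm* if its distance from $I$ exceeds $L$. A calm site $j$ has a position $h_v(j)$ in each $X_v$, with virtual sites corresponding by label. The map $h_v$ sends separated sets of calm sites to separated sets.

For a field $F_v$ on the sites of $X_v$, put $\tilde F_v(j)=F_v(h_v(j))$ at calm $j$, and $\tilde F_v(j)=0$ elsewhere.

Let $\mathcal F$ be generated by the history in the block and all values strictly above $V$. Given $\mathcal F$, the evolutions of the strings in the subtrees $T_v$ are independent. Each nonterminal $X_v$ then has independent entries with means in $[-\theta_+,\theta_+]$, because of the noise on its last edge. Therefore, **given $\mathcal F$, the fields $\tilde\Phi_v$ are independent and each satisfies (6).**

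A site $j$ is *$v$-clean* if it is calm and $\tilde\Phi_v(j)<1$. For such $j$ put $p_v(j)=\pi_v(h_v(j))$. By (5), consecutive clean sites map to consecutive positions. At real clean sites,
$$Z_v(p_v(j))=Y_v(j),\qquad\text{where }Y_v(j):=Z_v^*(j)+\tilde\xi_v(j).$$

A *misleading list* for $v\ne v'$ is a list of pairs of windows of real calm sites. Their starting points $(i_1,i_1'),(i_2,i_2'),\dots$ must increase by at least $L$ in each coordinate, and one of the following must hold:

- every $i_m=i'_m$, and every pair fails the inner-product test applied to $Y_v,Y_{v'}$;
- every $i_m\ne i'_m$, and every pair passes that test.

Write $J(j,r)=[j-rL,j+rL]$ for integers $r\ge1$.

- The vertex $v$ is *bad at $j$* if some $J(j,r)$ contains a separated set of at least $\beta r$ sites with $\tilde\Phi_v=1$.
- The site $j$ is *unlucky* if some $J(j,r)$ contains at least $\beta r$ sites of $I$, or a misleading list of at least $\beta r$ pairs.

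Let $b(j)$ be the number of $v\in V$ that are bad at $j$. Let $\phi(j)$ be the indicator that $j$ is unlucky.

### 5.1 Deterministic correctness

**Lemma 5.** Suppose $j$ is lucky and $v$ is not bad at $j$. Let $J=J(j,r)$. There is a union $E$ of fewer than $3\beta r$ intervals of $2L+1$ sites such that $j\notin E$ and all of $J\setminus E$ is $v$-clean. The gaps between consecutive points of $p_v(J\setminus E)$ contain at most $20\beta rL$ positions in total. Every $v$-clean $i\in J$ satisfies
$$|p_v(i)-p_v(j)-(i-j)|\le20\beta rL, \tag{7}$$
and the left side is zero if $r\le4$.

*Proof.* Take a maximal separated subset of $J\cap\{\tilde\Phi_v=1\}$, together with $I\cap J(j,r+1)$. Let $E$ be the $L$-neighbourhood of these points. There are fewer than $3\beta r$ of them, and none lies in $J(j,1)$. For $r\le4$ there are none at all.

The gaps of $J\setminus E$, or of $(J\setminus E)\cup\{i\}$, contain at most $9\beta rL$ sites. The corresponding gaps in $X_v$ contain at most $9\beta rL+m_0^\ell\beta r\le10\beta rL$ sites. By (5), those in $Z_v$ contain at most $20\beta rL$ positions. Both bounds follow. ∎

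**Lemma 6.** Suppose $j$ is lucky and neither $v$ nor $v'$ is bad at $j$.

(a) The positions $p_v(j)$ and $p_{v'}(j)$ are linked.

(b) If $\alpha\alpha'\le0$ and $(\alpha,\alpha')\ne(0,0)$, then $p_v(j)+\alpha$ and $p_{v'}(j)+\alpha'$ are not linked.

*Proof.* (a) Cut $[j,\infty)$ into consecutive windows. Call a window usable if it is clean for both $v$ and $v'$ and its two images match. Among the first $r$ windows, fewer than $18\beta r$ meet either set $E$ of Lemma 5. Fewer than $\beta r$ others fail to match, since they form a misleading list. In particular the first window is usable.

Take a match step at every usable window and skip everything else. If window $r+1$ is usable, the path reaches it after at least $(1-19\beta)r$ match steps. By (7), it has made at most $2(19+20)\beta rL$ skips. Since $78\beta<(1-19\beta)/10$, this path gives a link.

(b) Put $\omega=|\alpha-\alpha'|\ge\max(|\alpha|,|\alpha'|,1)$, and let $q=\lceil\omega/L\rceil$ and $r=4q$. Suppose a linking path exists, and consider its first $q$ match steps. They are preceded by at most $(q-1)L/10<\omega/10$ skips. So their windows lie within $3qL$ of $p_v(j)$ and $p_{v'}(j)$ respectively.

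Apply Lemma 5 to $J(j,r)$. The set $p_v(J\setminus E)$ extends at least $(1-29\beta)rL\ge3qL$ to each side of $p_v(j)$. The set $J\setminus E$ consists of runs, each mapped by a translation, with fewer than $3\beta r$ breaks between them. A break containing $m$ positions of $Z_v$ is met or straddled by at most $m/L+2$ disjoint windows. Hence all but $26\beta r$ of our windows in $Z_v$ are images of clean windows in $J$. The same holds for $v'$.

So at least $q-52\beta r\ge\beta r$ of the match steps pair images of clean windows, starting at sites $i$ and $i'$, say. By (7), $i-i'$ differs from $\alpha-\alpha'$ by less than $\omega/10+160\beta qL$. The second term is absent if $q=1$, and is at most $320\beta\omega$ if $q\ge2$. Thus $i\ne i'$.

Matching windows with $i\neq i'$ contain no virtual site. These pairs therefore form a misleading list in $J(j,r)$, contradicting that $j$ is lucky. ∎

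**Lemma 7.** The set $\Gamma_u=\{j:\phi(j)=0,\ b(j)\le D/10\}$ carries a frame. For real $j\in\Gamma_u$, the input to $G$ at position $\pi_u(j)$ differs from $(Y_v(j))_{v\in V}$ in at most $2b(j)$ coordinates.

*Proof.* For $j\in\Gamma_u$, let $S_j$ be the set of $v$ that are not bad at $j$. By Lemma 6(b), the entries of a column that belong to $S_j$ lie all to the left of the positions $p_v(j)$, all at them, or all to their right. Any two columns share a member of $S_j$. So the chosen sequence consists of columns left of $j$, then at most one column at $j$, then columns right of $j$.

Let $j$ be real. By Lemma 6(a), $(p_v(j))_{v\in S_j}$ is a column. It can be inserted in the sequence, replacing the column at $j$ if there is one. By maximality, the sequence has a column at $j$ with at least $D-b(j)$ entries. Let $\pi_u(j)$ be its index. At most $b(j)$ of its entries are missing and at most $b(j)$ come from bad vertices.

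Map virtual sites by label. The resulting map $\pi_u$ is strictly increasing, because the column at $j$ has an entry in $S_j\cap S_{j'}$ for any other $j'\in\Gamma_u$.

To prove (5), let $j<j'$ lie in $\Gamma_u$ and put $S=S_j\cap S_{j'}$, so $|S|\ge0.8D$. Regard each virtual position of $Z_u$ as a full column of equally labelled positions. Each column strictly between $\pi_u(j)$ and $\pi_u(j')$ has at least $\frac78|S|$ entries in $S$, all strictly between $p_v(j)$ and $p_v(j')$. By (7) with $r=\lceil(j'-j)/L\rceil$, each $v\in S$ has at most $\frac32(j'-j-1)$ such positions. Since $\frac87\cdot\frac32<2$, (5) follows. ∎

### 5.2 Faults are rare

A random subset of $\mathbb Z$ is *$\delta$-sparse* if it contains each fixed finite separated set $A$ with probability at most $\delta^{|A|}$. Expanding $\prod_j(1+(e^{w_j}-1)\chi(j))$ shows that its indicator $\chi$ satisfies, for every weight $w$,
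$$\log\mathbb E\,e^{\langle w,\chi\rangle}\le\delta\sum_j(e^{w_j}-1). \tag{8}$$

**Lemma 8.** Given $\mathcal F$, the sets $\{j:v\text{ is bad at }j\}$ are independent and $L^{-14}$-sparse. Unconditionally, the set of unlucky sites is $e^{-L/K}$-sparse.

*Proof.* *A covering argument.* Fix one type of witness from the definitions of bad and unlucky. For lists, the type includes the pair $v,v'$ and the choice between the two alternatives. A witness in $J(j,r)$ may be taken to have exactly $q=\lceil\beta r\rceil$ items. It has at most $\binom{3rL}{q}^2\le L^{3q}$ possible locations.

Suppose that prescribed witnesses in disjoint intervals, with $q$ items in total, all occur with probability at most $\vartheta^q$. Put $x=(L^3\vartheta)^\beta$ and assume $x\le1/2$. Then given disjoint intervals $J(j,r_j)$ all contain witnesses with probability at most $x^{\sum r_j}$.

Suppose every point of a separated set $A$ has a witness. The Vitali covering lemma selects disjoint witness intervals whose triples cover $A$. A tripled interval contains at most $7r_j$ points of $A$, so $\sum r_j\ge|A|/7$. Set $r_j=0$ for unselected $j$ and sum over all such vectors $(r_j)_{j\in A}$. The probability is at most
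$$(2x)^{|A|/7}\sum_{(r_j)}2^{-\sum r_j}=(2x)^{|A|/7}2^{|A|}.$$
So the set of sites with a witness of this type is $4(L^3\vartheta)^{\beta/7}$-sparse.

*Bad vertices.* Apply (6) with weight $\log L$ and use Markov's inequality. Given $\mathcal F$, the set $\{\tilde\Phi_v=1\}$ is $eL^{-t}$-sparse. In a union of witnesses from disjoint intervals, taking every second point gives a separated set. We may therefore take $\vartheta=(eL^{-t})^{1/2}$. Since $\beta(t/2-3)/7>14$, the first claim follows for large $L$.

*Sites of $I$.* Take $\vartheta=2De^{-L}$.

*Misleading lists.* Lists in disjoint intervals concatenate. Condition on the block history and fix a list of $q$ pairs of real calm windows. Sum $Y_v(i)Y_{v'}(i')$ over its $qL$ paired sites, and expand each product into four terms.

- The term $Z_v^*(i)Z^*_{v'}(i')$ has mean $\Theta(v,v')$ if $i=i'$. Otherwise its mean is at most $\theta_+^2\Theta(u,v)\Theta(u,v')\le(1-2\mu)\Theta(v,v')$. Each site occurs in at most two such terms, so they split into three families of independent terms.
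- For $\tilde\xi_v(i)Z_{v'}^*(i')$, let $o=v\wedge v'$. Condition on all values at $o$ and on everything in the branch of $o$ containing $v$. The terms become independent, with means of absolute value at most $\tau\Theta(o,v')\le\mu\Theta(v,v')/6$. The symmetric term is handled in the same way.
- Finally, $|\tilde\xi_v(i)\tilde\xi_{v'}(i')|\le\tau^2\le\mu\Theta(v,v')/6$.

So if the list is misleading, one of five sums deviates from its conditional mean by at least $\mu s^2qL/10$. Each is a sum of at most $qL$ bounded, conditionally independent terms. By Hoeffding's inequality we may take $\vartheta=e^{-L/K}$.

There are at most $m=2D^2+1$ types of unlucky site. If all of $A$ is unlucky, one type accounts for at least $|A|/m$ of its points. A union bound over the at most $m2^{|A|}$ choices of type and subset proves the second claim. ∎

## 6. The induction

Call a random field $F$ *$\alpha$-small* if for every $W$ there is $K_W$ such that
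$$\log\mathbb E\,e^{\langle w,F\rangle}\le K_W\,\alpha\|w\|_1\qquad\text{for all weights }w\le W.$$
Like $K$, the constant $K_W$ must not depend on $L$, the tree or the law of the string. By Hölder's inequality, smallness is preserved by sums of at most $K$ fields with coefficients in $[0,K]$.

Each $\tilde\Phi_v$ is $L^{-1}$-small, also conditionally on $\mathcal F$. By Lemma 8 and (8), $b$ and $\phi$ are $L^{-2}$-small. For $v\ne v'$, the product $\tilde\Phi_v\tilde\Phi_{v'}$ is $L^{-2}$-small, since conditional independence gives
$$\mathbb E\,e^{\langle w,\tilde\Phi_v\tilde\Phi_{v'}\rangle}\le\mathbb E\,e^{(K_W/L)\langle w,\tilde\Phi_{v'}\rangle}\le e^{K'_WL^{-2}\|w\|_1}. \tag{9}$$

The next lemma says that the error is mean-zero noise plus a second-order term.

**Lemma 9.** One can write $\xi_u=N_u+R_u$, where $R_u^2$ is $L^{-2}$-small and
$$\log\mathbb E\,e^{\langle a,N_u\rangle}\le K_WL^{-1}\|a\|_2^2 \tag{10}$$
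for every real function $a$ with finite separated support and $|a|\le W$.

*Proof.* Put $N_u=R_u=0$ at virtual sites. At real sites, write $Z^*(j)=(Z_v^*(j))_{v\in V}$ and put
$$N_u(j)=\sum_v\partial_vG(Z^*(j))\,\tilde\xi_v(j),\qquad R_u=\xi_u-N_u .$$

Fix $v$. Condition on the block history, on $X_u$, and on the evolution of the string in $T_v$. This fixes $\tilde\xi_v$. At calm real sites the variables $\partial_vG(Z^*(j))$ are independent and bounded, and by (4) they have mean zero. Hoeffding's lemma gives
$$\mathbb E\exp\sum_ja_j\,\partial_vG(Z^*(j))\,\tilde\xi_v(j)\le\mathbb E\exp\Big(K\sum_ja_j^2\tilde\Phi_v(j)\Big)\le e^{K_WL^{-1}\|a\|_2^2}.$$
Hölder's inequality over $v$ proves (10).

We claim that
$$|R_u|\le K\Big(b+\phi+\sum_{v\ne v'}|\tilde\xi_v\tilde\xi_{v'}|\Big).$$
Since $|R_u|\le K$, it suffices to consider a real $j$ with $b(j)=\phi(j)=0$. By Lemma 7, the output there is $G(Z^*(j)+\tilde\xi(j))$. If $\Phi_u(j)<1$, the claim is Taylor's theorem for the multilinear map $G$. If $\Phi_u(j)=1$, then (1) and (2) force $\sum_v|\tilde\xi_v(j)|\ge2\tau$ for large $\ell$. Each summand is at most $\tau$, so the sum over pairs is at least $2\tau^2$, and the claim holds again.

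Hence $R_u^2\le K(b+\phi+\sum_{v\ne v'}\tilde\Phi_v\tilde\Phi_{v'})$, which is $L^{-2}$-small by (9). ∎

Lemma 9 uses only (6) at strict descendants, so its constants do not accumulate with height. In particular, given $\mathcal F$, it applies at every $v\in V$. At terminal vertices take $N_v=R_v=0$.

**Proof of Proposition 4.** We derive two pointwise bounds. Both use $\kappa=C/\Lambda$ for a suitable $C\ge10$. Take $\ell$ so large that $\kappa\le1/t$.

*A crude bound.* For real $j\in\Gamma_u$, Lemma 7 and (2) bound the output error by $C\gamma(\sum_v|\tilde\xi_v(j)|+b(j))$. Using Cauchy–Schwarz, (1) and $\min(1,x^2)\le x$, we obtain
$$\Phi_u\le\kappa\sum_v\tilde\Phi_v+\kappa b+\phi. \tag{11}$$
This also holds outside $\Gamma_u$, where $\phi=1$ or $b>D/10\ge\Lambda/10$.

*A fine bound.* Apply (3) to $Z^*(j)+\tilde\xi(j)$ and $Z^*(j)$, both of which lie in $[-M,M]^V$. Bound the cross terms by
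$$\tilde\xi_v\tilde\xi_{v'}\le\tilde N_v\tilde\xi_{v'}+D\tilde R_v^2+\tilde\xi_{v'}^2/D.$$
Together with Lemma 7 and (1), this gives
$$\Phi_u\le\frac\kappa D\sum_v\tilde\Phi_v+F+b+\phi,\qquad F=\tau^{-2}\sum_{v\ne v'}c_{vv'}\big(\tilde N_v\tilde\xi_{v'}+D\tilde R_v^2\big). \tag{12}$$
The first two terms on the right together dominate a square. So (12) also holds where $b+\phi\ge1$.

The field $F$ is $L^{-2}$-small. For $\tilde R_v^2$ this is Lemma 9. For the other terms, condition on $\mathcal F$ and on the evolution in $T_{v'}$, and apply (10) with $a=w\tilde\xi_{v'}$:
$$\mathbb E\,e^{\langle w,\tilde N_v\tilde\xi_{v'}\rangle}\le\mathbb E\,e^{(K_W/L)\langle w,\tilde\Phi_{v'}\rangle}\le e^{K_W'L^{-2}\|w\|_1}.$$

*Combining the bounds.* If $w_j>2\log L$, then $tw_j\Phi_u(j)\le(e^{w_j}-1)/L$ deterministically. So we may assume $w\le2\log L$. Call $j$ light if $w_j\le2\log D$, and heavy otherwise. Use (12) at light sites and (11) at heavy sites:
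$$t\langle w,\Phi_u\rangle\le\underbrace{t\sum_v\langle w^{(1)},\tilde\Phi_v\rangle}_{S_1}+\underbrace{t\langle w^{(2)},F\rangle}_{S_2}+\underbrace{\langle w^{(3)},b\rangle+t\langle w,\phi\rangle}_{S_3}.$$
Here $(w^{(1)},w^{(2)},w^{(3)})$ equals $(\kappa w/D,\,w,\,tw)$ at light sites and $(\kappa w,\,0,\,w)$ at heavy sites.

Let $B$ be the right side of (6), so $B\ge\|w\|_1/L$. By Hölder's inequality it suffices to show that $\log\mathbb Ee^{3S_i}\le B$ for each $i$.

- By conditional independence, $\log\mathbb Ee^{3S_1}\le L^{-1}\sum_jD(e^{3w_j^{(1)}}-1)$. At a light site the summand is at most $3\kappa(e^{w_j}-1)$, by convexity. At a heavy site it is at most $D(e^{w_j/2}-1)\le e^{w_j}-1$.
- Since $w^{(2)}\le2\log D$, we have $\log\mathbb Ee^{3S_2}\le KL^{-2}\|w\|_1$.
- By Cauchy–Schwarz, Lemma 8 and (8),
$$\log\mathbb Ee^{3S_3}\le DL^{-14}\sum_j(e^{6w_j^{(3)}}-1)+e^{-L/K}\sum_j(e^{6tw_j}-1)\le K'L^{-2}\|w\|_1.$$
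The last step uses $e^x-1\le xe^x$, $e^{6w^{(3)}_j}\le L^{12}$ and $e^{6tw_j}\le L^{12t}$.

For large $L$ all three quantities are at most $B$. This completes the induction. ∎

**Corollary 10.** Fix $0<\eta<1$ and take $L$ large. Let $X_u$ be uniform of length $k\geq 1$, and put $\Xi=b+\phi+\sum_v\tilde\Phi_v$. With probability at least $1-e^{-\eta k/(2L)}$,
$$\sum_{j=1-k}^{2k}\Xi(j)<\eta k .$$
On this event the frame omits at most $\eta k$ real sites of $X_u$ and at most $2\eta k$ real positions of $Z_u$. The remaining entries of $Z_u$ and $Z_u^*$ are within $\ell^1$-distance $2M\sqrt\eta\,k$.

*Proof.* The field $\Xi$ is $L^{-1}$-small. Hölder's inequality over the $L$ residue classes gives $\log\mathbb E\exp(L^{-1}\sum_j\Xi(j))\le KkL^{-2}$. Markov's inequality gives the probability bound.

By (11), $\Phi_u\le\Xi$. So $\Gamma_u$ misses fewer than $\eta k$ sites of $[1-k,2k]$, and it contains virtual sites of this interval on both sides. Summing (5) over consecutive sites of $\Gamma_u$ bounds the omitted positions. Each remaining error is at most $2M\sqrt{\Phi_u(j)}$, and Cauchy–Schwarz finishes the proof. ∎

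## 7. Proof of Theorem 1

**(a)** We use a theorem of Yu and Polyanskiy [14, Theorem 1]: for $d\ge2$, the belief propagation recursion converges to the same limit from every nontrivial symmetric initial condition. In particular, suppose each spin at depth $\ell$ of the indel-free model is observed through an independent binary symmetric channel of fixed positive correlation. Then the Bayes error at the root tends to $\mathrm{err}(d,\theta)$ as $\ell\to\infty$.

Take $\theta_\pm=\theta$ and $m_0=2$. Let $f:\{\pm1\}^V\to\{\pm1\}$ be the Bayes rule for observation correlation $1/M$. Since $M$ does not depend on $\ell$, we may choose $\ell$ so that $f$ has error at most $\mathrm{err}(d,\theta)+\eta/4$. If $H<\ell$, first extend the tree to depth $\ell$ by simulating further substitutions.

Run the algorithm. For each column $z$ at the root, draw independent signs with means $z_v/M$ and apply $f$. The results form $\hat X$.

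For comparison, let $X^*(j)$ be obtained in the same way from the ideal column $Z^*(j)$. Given the spins at depth $\ell$, the signs drawn from it are independent with means $\sigma_v(j)/M$. So the events $X^*(j)\ne X(j)$ are independent, each with probability at most $\mathrm{err}(d,\theta)+\eta/4$.

For real $j$ in the root's frame, generate $\hat X(\pi(j))$ and $X^*(j)$ from the same uniform variables. Given the evolution, they disagree independently, with probability at most $\sqrt{D\,\Xi(j)}$. Indeed, if $b(j)=\phi(j)=0$, Lemma 7 bounds this probability by $\sum_v|\tilde\xi_v(j)|$. Otherwise the bound is trivial.

Now apply Corollary 10 with $\eta^2/(16D)$ in place of $\eta$. The frame omits at most $\eta k$ symbols from each string, and the conditional expected number of disagreements is at most $\eta k/4$. Two applications of Hoeffding's inequality, each with slack $\eta k/4$, complete the proof.

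**(b)** Reveal the entire history and the values of every site's process at all leaves, including leaves where it was deleted. The root bits are then conditionally independent. Their posterior errors $m_j$ are i.i.d., with mean tending to $\mathrm{err}(d,\theta)$ as $H\to\infty$.

Put $\nu=(\mathrm{err}(d,\theta)-\delta)/4$. For large $H$, we have $\sum_jm_j\ge(\delta+2\nu)k$ except with probability $e^{-2\nu^2k}$. Assume this holds, fix the estimator's output, and take $\eta\le\nu$. Each choice of deletions leaves at most $\delta k$ mismatches with conditional probability at most $e^{-2\nu^2k}$. There are at most $(2e/\eta)^{2\eta k}$ relevant choices. For small $\eta$, a union bound finishes the proof. ∎

## 8. Proof of Theorem 2

We may assume that $g$ is a multiple of $\Delta$. Write $\operatorname{dist}$ for the metric on $T$. Let $\mathcal E$ be the event that all strings have length at least $C_0\log n$.

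A subtree spanned by leaves of $T$ has *nodes*, which are its leaves and its vertices of degree three. They are joined by paths called *segments*. The subtree is *admissible* if all its segments have length at most $g$, except possibly one of length at most $2g$. A single leaf is admissible.

Orient an admissible subtree $A$ away from a longest segment. Let $A_x$ be the rooted binary tree below the node $x$. Call $A_x$ *proper* if its orientation agrees with that of $T$. A proper $A_x$ is an instance of Section 2 with
$$d=2,\qquad\theta_-=e^{-g},\qquad\theta_+=e^{-\Delta},\qquad m_0=2^{g/\Delta},$$
and hit probability at most $2\varepsilon g/\Delta$. Note that $2\theta_-^2>1$.

### 8.1 Measuring distances

**Lemma 11.** Let $A_x$ and $B_y$ be fixed, known and proper, with neither of $x,y$ an ancestor of the other. For small $\varepsilon$ and large $C_0$, one can compute $\min(\operatorname{dist}(x,y),11g)$ in polynomial time, with $\mathbb P(\mathcal E\text{ and failure})\le n^{-10}$.

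*Proof.* Fix a small $\nu>0$ and a large penalty $P$. Give an order-preserving partial matching of strings $Z,Z'$ the value
$$\sum_{\text{matched }(i,i')}Z(i)Z'(i')-P\cdot\#\{\text{unmatched positions}\}.$$
Let $\operatorname{sc}(Z,Z')$ be the maximum value divided by the average of the two lengths. It is computable by dynamic programming.

First consider the ideal strings, conditionally on the history. Let $N$ be their average length and let $\rho=\operatorname{dist}(x,y)$. A product $Z_x^*(i)Z_y^*(i')$ has mean $e^{-\rho}$ if the two entries belong to the same site, and mean zero otherwise. As in Lemma 8, the products in a fixed matching split into three families of independent terms. So their sum is within $\nu N$ of its mean except with probability $6e^{-\nu^2N/(18M^4)}$.

A matching of positive value leaves at most $M^2N/P$ positions unmatched. There are $\exp(o(1)N)$ such matchings as $P\to\infty$. So for large $P$, we have $\operatorname{sc}(Z_x^*,Z_y^*)\le e^{-\rho}+\nu$ except with probability exponentially small in $N$.

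Suppose $\rho\le11g$. Each site of $X_{x\wedge y}$ is hit on the way to $x$ or $y$ independently, with probability at most $22\varepsilon g/\Delta$, and has boundedly many descendants there. For small $\varepsilon$, the true matching therefore leaves at most $\nu N/P$ positions unmatched, except with probability exponentially small in $|X_{x\wedge y}|$. The concentration bound for this matching then gives $\operatorname{sc}(Z_x^*,Z_y^*)\ge e^{-\rho}-3\nu$.

Deleting one entry changes the maximum value by at most $M^2+P$. Changing an entry by $h$ changes it by at most $M|h|$. So by Corollary 10 with small $\eta$, the scores $\operatorname{sc}(Z_x,Z_y)$ and $\operatorname{sc}(Z_x^*,Z_y^*)$ differ by at most $\nu$, except with probability exponentially small in $\min(|X_x|,|X_y|)$.

Output the $\hat\rho\in\{\Delta,2\Delta,\dots,11g\}$ for which $e^{-\hat\rho}$ is closest to $\operatorname{sc}(Z_x,Z_y)$. This is correct if $8\nu<e^{-11g}(e^\Delta-1)$. On $\mathcal E$ all the lengths above are at least $C_0\log n$, which gives the probability bound. ∎

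The algorithm does not know which subtrees are proper, so we take a vote. Call a pair of disjoint trees $A_x,B_y$ *valid* if the path from $x$ to $y$ meets them only at its endpoints.

To *query* a pair, take the four nodes $x_1,\dots,x_4$ two levels below $x$, treating a leaf as both of its own children. Take $y_1,\dots,y_4$ similarly. Run the procedure of Lemma 11 on each $(A_{x_i},B_{y_i})$, subtract the known lengths $\operatorname{dist}(x,x_i)+\operatorname{dist}(y,y_i)\le4g$, and truncate at $7g$. Return the most common result.

Suppose the pair is valid. Consider the union of $A_x$, $B_y$ and the connecting path, and let $o$ be its vertex closest to the root of $T$. All edges of the union point away from $o$. The vertex $o$ is not a leaf, so it lies in at most one of the eight trees $A_{x_i},B_{y_i}$.

For at least three indices $i$, then, $o$ lies in neither tree. Both trees are proper, and the path between them leaves each root upwards. So Lemma 11 applies to these indices. Thus **a valid query returns $\min(\operatorname{dist}(x,y),7g)$**, with $\mathbb P(\mathcal E\text{ and failure})\le3n^{-10}$. We assume nothing about invalid queries.

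### 8.2 Building the tree

We use the forest invariant and the disjointness test of Mihaescu, Hill and Rao [6].

Two vertex-disjoint admissible subtrees $A,B$ are joined in $T$ by a unique path, from $a\in A$ to $b\in B$, of some length $\rho$. Call $(a,b,\rho)$ their *connection*. Since $T$ is binary, $a$ is interior to a segment unless $A$ is a single leaf. The same holds for $b$.

**Lemma 12.** Suppose all valid queries between $A$ and $B$ are answered correctly. Then one can decide in polynomial time whether $\rho\le2g$ and, if so, find the connection.

*Proof.* List all candidates $(a,b,\rho)$ on the $\Delta$-grid with $\rho\le2g$. A candidate predicts the answer
$$\min\big(\operatorname{dist}(x,a)+\rho+\operatorname{dist}(b,y),\ 7g\big)$$
whenever $a\notin A_x\setminus\{x\}$ and $b\notin B_y\setminus\{y\}$. The true connection, whatever its length, makes only correct predictions. So it suffices to show that distinct triples $(a,b,\rho)$ and $(a',b',\rho')$ with $\rho\le\min(\rho',2g)$ make a conflicting prediction.

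If $A$ is a single leaf, let $x$ be that leaf. Otherwise, choose an endpoint $x_1$ of the segment containing $a$, on a side of $a$ that does not contain $a'$. If $a\notin A_{x_1}$, put $x=x_1$. If $a\in A_{x_1}$, let $x$ be the other child of $x_1$. In both cases $A_x$ contains neither $a$ nor $a'$. In all cases $\operatorname{dist}(x,a)\le2g$, and $a$ lies on the path from $x$ to $a'$.

Choose $y$ in the same way. The first triple predicts a distance of at most $6g$ for $(x,y)$. Before truncation, the second predicts a distance larger by $\operatorname{dist}(a,a')+\operatorname{dist}(b,b')+\rho'-\rho>0$. ∎

**Proof of (a).** Maintain vertex-disjoint admissible subtrees that cover the leaves, starting with the single leaves. In each round, find all connections of length at most $2g$. Merge the first pair, in a fixed order, whose union with the connecting path is admissible and disjoint from the other subtrees. The connection determines the merged tree and its lengths. If there is no such pair, stop and report failure.

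Disjointness can be tested from the known connections. A third subtree $A'$ meets the path joining $A$ and $B$ exactly when
$$\operatorname{dist}(A,A')+\operatorname{dist}(A',B)\le\operatorname{dist}(A,B).$$

While two or more subtrees remain, a merge is available. Take a lowest vertex $z$ such that $T_z$ is not contained in one subtree. If $z_1,z_2$ are its children, then $T_{z_1}\subseteq A$ and $T_{z_2}\subseteq B$ for distinct subtrees $A,B$.

- If neither contains $z$, then $A=T_{z_1}$ and $B=T_{z_2}$. Merging them gives $T_z$, which is admissible and meets no other subtree.
- Otherwise, say $z\in A$. Then $B=T_{z_2}$. Adding the edge $zz_2$ subdivides a segment of $A$, and all the other new segments are edges of $T$. The result is again admissible and meets no other subtree.

So correct answers to valid queries produce $T$. By Lemma 12, the resulting sequence of forests is deterministic and does not depend on the answers to invalid queries. This sequence involves a fixed set of at most $4n^3$ valid queries. A union bound over them proves (a). ∎

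### 8.3 The optimal root length

**Proof of (b).** Let $\chi$ be the number of sites that one site produces on an edge. For $\lambda>0$,
$$\mathbb Ee^{-\lambda\chi}\le\exp\big(-\lambda+(1-e^{-\lambda})(p_de^\lambda-p_i)\big).$$
In the first case this is at most $e^{-\lambda+2p\lambda^2}$ for $\lambda\le1$, and we take $\lambda=1/(1+4pH)$. In the second case we take $\lambda=\log(1+b)$, and the bound is at most $e^{-\lambda}$.

In both cases, iterating along the path to a vertex $x$ gives $\mathbb Ee^{-\lambda|X_x|}\le e^{-\lambda k/2}$. Hence $\mathbb P(|X_x|\le k/4)\le e^{-\lambda k/4}$. For the stated $k$, a union bound over vertices gives $\mathbb P(\mathcal E)\ge1-1/n$. ∎

**Proof of (c).** Let $n=2^H$ be large, and assign the leaf labels uniformly at random.

With probability at least $0.9$, the leaf strings have total length at most $10nk$. There are at most $3^{10nk+n+1}$ such inputs, and at least $n!/2^n$ equally likely topologies. So $k=\Omega(\log n)$ is necessary. This proves the claim when $pH\le12$.

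Now let $pH>12$. We use extinction of strings, an obstruction noted in [12, 13]. A site produces $0$ or $2$ sites with probability $q=p(1-p)$ each, and one site otherwise. The probability $u_m$ that it has a descendant $m$ edges down a fixed path satisfies $u_{m+1}=u_m-qu_m^2$. Hence $u_m\le1/(qm)$. For $m=\lceil H/2\rceil-2$ this gives $u_m\le6/(pH)\le1/2$.

By Markov's inequality, with probability at least $0.95$, at least half of the vertices at depth $\lfloor H/2\rfloor$ hold at most $40k$ sites. Fix a path of $m$ edges below each such vertex. Independently, each path ends in an empty string with probability at least
$$(1-u_m)^{40k}\ge e^{-480k/(pH)}.$$
This exceeds $n^{-1/4}$ if $k\le c\,p\log^2n$ for a small constant $c$. There are $\Omega(\sqrt n)$ paths. So with probability at least $0.95-o(1)$, some vertex at height two holds the empty string.

Permuting the four labels below the first such vertex leaves the data unchanged and yields three equally likely topologies. The success probability is therefore at most $1/3+0.05+o(1)<1/2$. ∎
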